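# The K-User DM Broadcast Channel with Two Groupcast Messages: Every Lower Semicomputable Boundary Is a Capacity Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** The shapes that the capacity region of the discrete memoryless broadcast channel can take with two groupcast messages are studied. If the transition probabilities are rational, the boundary of the region is concave and can be approached from inside by an algorithm. We show that every non-increasing Lipschitz function $f:[0,1]\to[0,1]$ with these two properties occurs. For each such $f$ we construct a nine-receiver channel and determine its entire capacity region, which is given by two linear inequalities and one inequality containing $f$. This holds for two nested messages, and also for a unicast and a multicast message with disjoint groups of receivers. Consequently, the fractional parts of the sum capacities of rational channels are exactly the lower semicomputable numbers in $[0,1)$. In particular, one fixed finite channel has a sum capacity whose fractional part is Chaitin's halting probability. Achievability uses superposition coding over long blocks. The converse shows that a good code is close to a linear code built from permutations of the time axis, with an error proportional to its loss in rate.

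## I. Introduction

A transmitter is to send two independent messages over a $K$-receiver discrete memoryless (DM) broadcast channel (BC), each to a prescribed group of receivers. For two receivers and nested groups, Körner and Marton [2] showed that superposition coding achieves capacity. That scheme fails with three receivers [3], [4], and the known capacity results for larger $K$ require special structure.

Salman and Varanasi [1] gave a general class of inner bounds for two groupcast messages, based on rate-splitting, superposition coding and non-unique decoding. They proved it optimal for certain partially ordered channels and certain combination networks, recovering results of Saeedi Bidokhti, Prabhakaran and Diggavi [5] along the way. This line of work aims at a description of the capacity region that holds for every channel and can be evaluated. Körner [8] proposed computability as the precise form of the latter requirement.

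Recent work has sharpened the question. Huang, Liu and Liu [6] showed that Marton's inner bound is not tight. Salek and Smith [7] gave a single-letter formula for two receivers with unbounded auxiliary alphabets, and left open whether it can be evaluated effectively. Undecidability is known for channels with memory [9], network coding [10] and linear information inequalities [11]. The result closest to ours is [12], where the capacities of acyclic Gaussian relay networks are shown to be exactly the nonnegative lower semicomputable numbers. That model has continuous alphabets and relays that process their observations. The model here has one hop, one encoder, finite alphabets and no feedback.

### A. Main Contributions

Theorem 1 characterizes, up to an affine normalization, the Lipschitz curves that occur as capacity boundaries with two groupcast messages. The only conditions are concavity and lower semicomputability. The theorem determines the whole capacity region of each channel that it constructs. Its form is modeled on the characterization by Hochman and Meyerovitch [13] of the entropies of multidimensional shifts of finite type.

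Two ingredients are needed. The first is a finite set of local rules on permutations for which the attainable frequencies of two marks are described by $f$. It rests on the theorem of Bowen, Chapman and Vidick [14], which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ [16] and was used in [15] to refute the Aldous–Lyons conjecture. The second is a channel that forces good codes to obey these rules. It rests on the proof of Marton's polynomial Freiman–Ruzsa conjecture [17] and on a new rigidity lemma for erasures. Both ingredients have error bounds that are *linear* in the amount of violation, and this is why the converse is exact.

Section II gives the model and the results we import. Section III states the main theorem. Section IV introduces the local rules, Section V builds the channel, and Section VI finds its capacity region. Section VII concludes, and the longer proofs are in the appendices.

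## II. System Model and Preliminaries

### A. System Model

A DM BC has input $X$ and outputs $Y_1,\dots,Y_K$. It is *rational* if its alphabets are finite and its transition probabilities are rational. Messages are independent and uniform, the average error probability must vanish, and logarithms are binary. We consider two message sets.

- **Nested:** $M_0$ is intended for all receivers and $M_1$ for Receiver 1.
- **Disjoint:** $M_0$ is intended for Receivers $2,\dots,K$ and $M_1$ for Receiver 1.

In the notation of [1] these are $\mathsf E=\{1,\overline\phi\}$ and $\mathsf E=\{1,\overline 1\}$. The rates are $R_0$ and $R_1$.

### B. Just Enough Computability Theory

A real number is *lower semicomputable* if the set of rationals below it is recursively enumerable (r.e.). A function $f:[0,1]\to[0,1]$ is lower semicomputable if $\{(x,y)\in\mathbb Q^2:0\le x<1,\ y<f(x)\}$ is r.e.

**Lemma 1.** For any groupcast message set, the capacity region of a rational DM BC is the closure of an r.e. set of rational points.

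*Proof.* Fix any encoder of length $n$. Coding across blocks, with the other messages treated as noise, achieves the rate $\min_{k\in S}I(M_S;Y_k^n)/n$ for the message $M_S$ intended for the group $S$. By Fano's inequality these tuples exhaust the capacity region. They are computable. Enumerate the nonnegative rational tuples whose nonzero coordinates lie strictly below those of some such tuple. ∎

### C. Imported Results

Let $d[A;B]=H(A'+B')-\frac12H(A)-\frac12H(B)$, where $A',B'$ are independent copies of $A,B$.

**Fact 1** ([17, Theorem 1.8 and Lemma A.2]). Let $A,B$ take values in $\mathbb F_2^N$.

(a) There is a subspace $\Gamma$ whose uniform distribution $U_\Gamma$ satisfies $d[A;U_\Gamma]\le 11\,d[A;B]$.

(b) With $\Sigma=A+B$, the average over $z\sim\Sigma$ of $d[(A|\Sigma=z);(B|\Sigma=z)]$ is at most $3I(A;B)+2H(\Sigma)-H(A)-H(B)$.

Let $\tau$ be the normalized trace and $\|A\|_2^2=\tau(A^*A)$. In the next statement, questions and answers are padded to a common length.

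**Fact 2** ([14, Theorem 2.31]). From a Turing machine $\mathcal M$ one can construct in polynomial time a game of the following form, with $s$ polynomial in $|\mathcal M|$. A uniform seed $r\in\{0,1\}^s$ determines two questions $q_0(r),q_1(r)$. Each answer has $s$ *readable* bits and $s$ other bits. The seed and the readable bits of both answers determine a system of affine equations over $\mathbb F_2$, and the answers are accepted if they satisfy it. The questions and the equations are computed in time polynomial in $|\mathcal M|$.

A *strategy* assigns to each question $q$ a family of $2s$ commuting Hermitian involutions on a common finite-dimensional space, with joint spectral projections $P^q_u$. The answers $(u,v)$ to $(q,q')$ have probability $\tau(P^q_uP^{q'}_v)$.

(a) If $\mathcal M$ halts, some strategy made of signed permutation matrices wins with probability one. Its readable matrices are diagonal, and the families of $q_0(r)$ and $q_1(r)$ commute for every $r$.

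(b) Otherwise, every strategy wins with probability at most $1/2$.

**Fact 3** ([18]). Let $F$ map a finite group to $D\times D$ unitary matrices, with $\|F(u)F(v)-F(uv)\|_2\le\epsilon<1/16$ for all $u,v$. Then some unitary representation of dimension between $D$ and $(1+O(\epsilon^2))D$ is everywhere within $O(\epsilon)$ of $F\oplus I$. The implied constants are absolute.

We also use two elementary observations.

- **(E1)** If each bit of a string $B$ is retained independently with probability $c$ and otherwise erased, the result has conditional entropy at least $cH(B|U)$ given $U$ and the erasure pattern. This follows from the chain rule.
- **(E2)** A matrix with $k$ nonzero rows and at most $j$ nonzero entries in each row and column has rank at least $k/j^2$. To see this, greedily choose rows with disjoint supports.

## III. The Possible Capacity Regions

**Theorem 1.** Let $f:[0,1]\to[0,1]$ be non-increasing and Lipschitz, and put $f(x)=f(0)$ for $x<0$. The following are equivalent.

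(i) $f$ is concave and lower semicomputable.

(ii) For some integers $a,b\ge2$, some rational nine-receiver DM BC has as its capacity region for the nested messages the set of nonnegative pairs satisfying
$$R_0\le a+1,\qquad R_0+R_1\le a+b+1,\qquad 2R_0+R_1\le 2a+b+f(R_0-a).\tag{1}$$

(iii) For some integers $a,b\ge2$, some rational nine-receiver DM BC has as its capacity region for the disjoint messages the set of nonnegative pairs satisfying
$$R_0\le a+1,\qquad R_1\le b,\qquad R_0+R_1\le a+b-1+f(R_0-a).\tag{2}$$

*Proof that (ii) or (iii) implies (i).* The last inequality in (1) or (2) is the active one for $a\le R_0\le a+1$. Hence $f$ is concave, because capacity regions are convex. Let $0\le x<1$. In case (ii), $y<f(x)$ holds exactly when some point enumerated in Lemma 1 has $R_0\ge a+x$ and $2R_0+R_1>2a+b+y$. Case (iii) is the same. ∎

The other implications are proved in Sections IV–VI. They extend to every $K\ge9$ by duplicating Receiver 9.

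**Corollary 1.** A number in $[0,1)$ is the fractional part of the sum capacity of a rational DM BC with two groupcast messages if and only if it is lower semicomputable.

*Proof.* Necessity follows from Lemma 1. For sufficiency take $f$ constant in (2). ∎

**Example 1.** Let $f$ be constant and equal to Chaitin's halting probability $\alpha$ [23], which is lower semicomputable but not computable. Then (1) has the same three left-hand sides as the capacity region of a combination network with two common receivers [1], [5]. The last right-hand side is $2a+b+\alpha$, and no algorithm computes its digits.

**Remark 1 (Some converses cannot be proved).** Fix the channel of Example 1 and any sound, recursively axiomatized theory. The rational upper bounds on $2R_0+R_1$ that are provable in the theory form an r.e. set. If their infimum were the true maximum, $\alpha$ would be computable. So all provable converses for this one channel stay a fixed positive distance from capacity. In particular, no formula that can be evaluated to arbitrary accuracy gives its capacity region, even a formula devised for this channel alone.

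## IV. Local Rules with Prescribed Frequencies

**Definition 1.** A *structure* is a finite set $\Omega$ with a list of permutations and a labelling $\ell$ of its points by binary strings. Words in the permutations and their inverses act on $\Omega$.

A *system* consists of a finite set $\mathcal W$ of words, including the empty word, and a *rule*. At a point $\omega$, the rule reads the *view* $(\ell(w\omega))_{w\in\mathcal W}$. It either rejects or outputs a list of pairs of words in $\mathcal W$. The point is *legal* if the rule does not reject and $w\omega=w'\omega$ for every listed pair $(w,w')$.

The number of illegal points is $\beta$, and the structure is legal if $\beta=0$. A system is *finite* if its labels have a fixed length.

For $\mu\ge0$ let $h(\mu)=\max_{0\le x\le1}\,(\mu x+f(x))$.

**Theorem 2.** Let $f$ be as in Theorem 1(i). There are positive integers $L,\lambda$ and a finite system with two distinguished label bits, set at $\xi$ and $\eta$ points respectively, with the following properties.

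(a) Let $x\in[0,1)$ and $y\ge0$ be dyadic rationals with $y<f(x)$ or $y=0$. Some nonempty legal structure has $\xi=x|\Omega|/L$ and $\eta=y|\Omega|/L$.

(b) Every structure satisfies, for all $\mu\ge0$,
$$\mu\xi+\eta\le h(\mu)|\Omega|/L+\lambda(1+\mu)\beta.\tag{3}$$

The proof is in Appendices C and D. In outline, the marks are carried by the nodes of binary trees. A node at height $N$ claims that a point with $N$-bit coordinates lies below the graph of $f$. Fact 2 provides a certificate for this claim whose overhead is polynomial in $N$. Such nodes have density $2^{-N}$, so all the certificates fit in bounded volume.

## V. The Channel and Its Rigidity

Fix the system of Theorem 2. Constants in $O(\cdot)$ in this section depend only on this system. All matrices are over $\mathbb F_2$.

### A. Linear Tests

A structure on $n$ points is described by permutation matrices $P_i$, their inverses $P_i'$, and one diagonal matrix $D_j$ for each label bit. Let $D_\xi,D_\eta$ correspond to the distinguished bits.

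The diagonal matrix $E_v$ that marks the points with view $v$ is a product of conjugates of the $D_j$ and $I+D_j$. Legality therefore amounts to finitely many polynomial equations: $E_v=0$ if $v$ is rejected, and $E_v(P_w+P_{w'})=0$ if $v$ produces the pair $(w,w')$. By (E2), $\beta$ is at most four times the sum of the ranks of their left-hand sides.

By naming intermediate results, we obtain a list of matrices $A_1,\dots,A_d$ that includes the $P_i,P_i',D_j$, together with equations of the form
$$A_iA_j+A_k+A_l=0.\tag{4}$$
The constants $I$ and $0$ are allowed as symbols in (4). We list each equation $P_iP_i'+I=0$ twice.

A *copy* $v$ consists of a *base string* $s\in\mathbb F_2^n$ and strings $v[A_i]\in\mathbb F_2^n$, one for each symbol. Put $v[I]=s$ and $v[0]=0$. Given arbitrary $n\times n$ matrices $A_i$, the *ideal distribution* makes the base strings of all copies independent and uniform, and sets $v[A_i]=A_is$.

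For an $N\times N$ matrix $A$ and uniform $s\in\mathbb F_2^N$, erase each of the $2N$ bits of $(s,As)$ independently with probability $1/2$. Write the entropy of the result as $3N/4+\Delta(A)$. Here and below, all entropies are conditioned on the erasure patterns. A permutation matrix has $\Delta=0$.

We use three kinds of tests, each on copies of its own.

1. For an equation (4), use copies $v,v'$ and output $s'+v[A_j]$ and $v'[A_i]+v[A_k]+v[A_l]$. The ideal entropy is $n+\operatorname{rank}(A_iA_j+A_k+A_l)$.
2. For $P_i$, output $s$ and $v[P_i]$, with each bit erased with probability $1/2$. The ideal entropy is $3n/4+\Delta(P_i)$.
3. For $D=D_j$, use copies $v,v'$ and put $w=v[D]+v'[D]$. Output $s,\ s',\ s+w,\ s'+w$, with each bit erased with probability $1/2$. The ideal entropy is $3n/2+\Delta(\widetilde D)$, where
$$\widetilde D=\begin{pmatrix}I+D&D\\D&I+D\end{pmatrix}.$$
The matrix $\widetilde D$ is always an involution, and it is a permutation matrix when $D$ is diagonal.

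A *bundle* $V$ consists of the $m\ge2$ copies needed to run all the tests. Let $S\in\mathbb F_2^{mn}$ collect its base strings, and let $\mathsf T(V)$ collect the test outputs.

### B. The Channel

Take two bundles $V,V'$. Let $g_1$ be the cyclic shift of the $m$ copies, and let $g_2$ add the second copy to the first. These two matrices generate the algebra of all $m\times m$ matrices. Define
$$G_2=V,\quad G_3=V',\quad G_4=V+V',\quad G_5=V+g_1V',\quad G_6=V+g_2V',\quad G_7=\mathsf T(V).$$
Let $ne_k$ be the ideal entropy of $G_k$ for a legal structure, and let $nu_k$ be its entropy when $V,V'$ are independent and uniform. The numbers $e_k,u_k$ are multiples of $1/16$ that do not depend on $n$ or on the structure. For $k\le6$ we have $e_k=m$.

For $2\le k\le7$ let $B_k=s+v[D_\eta]$. It is taken from the first copy of $V'$ if $k\in\{2,7\}$, and from the first copy of $V$ otherwise. Then $B_k$ is independent of $G_k$ under the uniform distribution and under every ideal distribution. Let $B_8=s+v[D_\xi]$, taken from the first copy of $V$.

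All these operations act separately on each of the $n$ positions, so they define a memoryless channel. One channel use carries $t$ positions, where $t>L$ is a large multiple of 16 chosen in Section VI-B. Put
$$c=L/t,\qquad b=2mt+2.$$
Let $\widehat B_k$ be $B_k$ with each bit retained with probability $c$ and otherwise erased.

For a sufficiently large integer $a$, the input also contains the following noiseless links:

- $W$, of 2 bits;
- $Z$, of $a+1$ bits;
- $Q_k$, of $a-1-t(u_k-e_k)$ bits, for $2\le k\le7$;
- $Q_8$, of $a$ bits.

The outputs are
$$Y_1=(S,S',W,Z),\qquad Y_k=(G_k,\widehat B_k,W,Q_k)\ \ (2\le k\le7),\qquad Y_8=(\widehat B_8,Q_8),\qquad Y_9=Z.$$
This is the channel for Theorem 1(ii). For Theorem 1(iii), delete $Z$ from $Y_1$.

Over $\nu$ uses, that is, $n=t\nu$ positions, subadditivity gives
$$H(Y_k)\le ne_k+cn+(a+1)\nu\quad(2\le k\le7),\qquad H(Y_8)\le cn+a\nu.\tag{5}$$
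Equality holds for uniform inputs.

### C. Rigidity

The next two lemmas are proved in Appendices A and B. Their constants are absolute.

**Lemma 2 (Linearization).** Let $V=(S,T)$ and $V'=(S',T')$ be binary random vectors of the same length, with $S,S'\in\mathbb F_2^N$. Suppose that $H(S,S'|U)\ge2N-\epsilon$ and that $H(V|U)$, $H(V'|U)$, $H(V+V'|U)$ are all at most $N+\epsilon$. Then there is a random matrix $\mathbf A$ such that, for every linear map $\Lambda$,
$$\big|H(\Lambda(V,V')|U)-\mathbb E\operatorname{rank}\Lambda_{\mathbf A}\big|=O(\epsilon),\qquad\text{where }\Lambda_{\mathbf A}(s,s')=\Lambda(s,\mathbf As,s',\mathbf As').$$

**Lemma 3 (Erasure test).** If $A$ is invertible, then $\Delta(A)\ge0$, and $\operatorname{rank}(A+\Pi)=O(\Delta(A))$ for some permutation matrix $\Pi$.

For any joint distribution of $(U,V,V')$ on $n$ positions, define
$$\delta_1=2mn-H(S,S'|U)\ge0,\qquad \delta_k=H(G_k|U)-ne_k\quad(2\le k\le7),\qquad\epsilon=\max_{1\le k\le7}\delta_k.$$

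**Proposition 1.** There is a constant $\kappa$, depending only on the system, such that some random structure on $n$ points satisfies $\mathbb E\beta\le\kappa\epsilon$ and
$$n-H(B_k|G_k,U)\le\mathbb E\eta+\kappa\epsilon\quad(2\le k\le7),\qquad n-H(B_8|U)\le\mathbb E\xi+\kappa\epsilon.$$

*Proof.* Call two random matrices *close* if their difference has expected rank $O(\epsilon)$.

Lemma 2 with $N=mn$ gives $\mathbf A$, which consists of $d$ blocks $\mathbf A_i$ of size $mn\times mn$. The conclusion of the lemma is preserved by averaging over erasure patterns and by replacing $\mathbf A$ with a close matrix.

For $G_5$ and $G_6$, the rank in Lemma 2 is $mn$ plus the rank of the stacked commutators $\mathbf A_ig+g\mathbf A_i$, with $g=g_1$ and $g=g_2$ respectively. These commutators are therefore close to zero. So are the commutators of $\mathbf A_i$ with the $m\times m$ matrix units $E_{jk}$, which are fixed polynomials in $g_1,g_2$. Hence $\mathbf A_i=\sum_j\mathbf A_iE_{j1}E_{1j}$ is close to $\sum_jE_{j1}\mathbf A_iE_{1j}$, which has the form $I_m\otimes A_i$. Thus every linear function of $(V,V')$ has, up to $O(\epsilon)$, its expected ideal entropy for random $n\times n$ matrices $A_i$.

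Apply this to $G_7$. The sum of the ranks of all equations (4), all $\Delta(P_i)$ and all $\Delta(\widetilde D_j)$ has expectation at most $O(\epsilon)$.

Put $r_i=\operatorname{rank}(P_iP_i'+I)$. There is an invertible $\overline P_i$ within rank $r_i$ of $P_i$, and it satisfies
$$\Delta(P_i)+2r_i\ge\Delta(\overline P_i)+r_i.$$
Since $r_i$ was counted twice, we obtain a sum of nonnegative terms, and each has expectation $O(\epsilon)$. By Lemma 3, every $P_i$ and every $\widetilde D_j$ is close to a permutation matrix.

Let $(\Pi_1\ \Pi_2)$ be the top half of the permutation matrix close to $\widetilde D_j$. Then $\Pi_1+\Pi_2+I$ is close to zero, so by (E2) it has $O(\epsilon)$ nonzero rows in expectation. Wherever its $i$th row vanishes, the $i$th row of $\Pi_2$ is zero or the $i$th unit vector. Hence $D_j$, which is close to $\Pi_2$, is close to a diagonal matrix.

These permutation and diagonal matrices define the structure. Since (4) holds up to expected rank $O(\epsilon)$, each named matrix is close to the value computed from the structure. The legality equations therefore have expected rank $O(\epsilon)$, and so $\mathbb E\beta=O(\epsilon)$.

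Finally, under the ideal distribution $B_k$ is independent of $G_k$ and has entropy $\operatorname{rank}(I+D_\eta)$. Its expectation is $n-\mathbb E\eta$ up to $O(\epsilon)$. The same argument applies to $B_8$. ∎

## VI. The Capacity Region

### A. Achievability

Take $x,y$ and a legal structure as in Theorem 2(a), and a rational $p\in[0,2]$. By taking disjoint copies, assume that the structure has $n=t\nu$ points and that $p\nu$ is an integer.

Put uncoded bits of $M_1$ on $S$, on $S'$ and on $p\nu$ bits of $W$. Fill the other strings according to the ideal distribution. Then add a word $U_0$ that is uniform on all input bits not carrying uncoded bits of $M_1$, leaving $Z$ aside. Receiver 1 reads $b-2+p$ bits of $M_1$ per use.

The resulting input is uniform, so (5) holds with equality. For $2\le k\le7$,
$$H(Y_k|U_0)=ne_k+c(n-\eta)+p\nu.$$
Since $c\eta=y\nu$ and $c\xi=x\nu$, we get
$$I(U_0;Y_k)=\nu(a+1-p+y)\quad(2\le k\le7),\qquad I(U_0;Y_8)=\nu(a+x).$$
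Random coding of $M_0$ on $U_0$ over many blocks achieves the minimum of these quantities. The link $Z$ carries $M_0$ uncoded to Receiver 9.

The choice $p=1-x+y$ gives the pair $(a+x,\ b-1-x+y)$. The choice $x=0$, $p=2$ gives $(a-1+y,\ b)$. Closure and time sharing yield (2).

For the nested messages, Receiver 1 reads $M_0$ from $Z$, and the remaining $a+1-R_0$ bits of $Z$ carry more of $M_1$. This turns (2) into (1).

### B. Converse

Let $\mu_0$ be a Lipschitz constant of $f$. Choose $t$ so large that
$$c(1+\mu_0)(1+\lambda)\kappa\le1/2.\tag{6}$$
This is possible because $\kappa$ and $\lambda$ do not depend on $t$.

Consider a sequence of reliable codes of length $\nu$, and put $n=t\nu$. Let $R_1'=R_1$ in case (iii), and $R_1'=R_1-(a+1-R_0)$ in case (ii). It suffices to prove (2) for $(R_0,R_1')$. We omit the $o(\nu)$ terms that come from Fano's inequality.

Receiver 9 gives $\nu R_0\le(a+1)\nu-H(Z|M_0)$, so $R_0\le a+1$. Receiver 1 gives $\nu R_1\le H(Y_1|M_0)$. With $U=(M_0,W)$, in both cases
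$$\nu R_1'\le H(S,S',W|M_0)=H(W|M_0)+2mn-\delta_1.\tag{7}$$
In particular $R_1'\le b$.

For $2\le k\le7$, use $\nu R_0\le H(Y_k)-H(Y_k|M_0)$, together with (5) and (E1):
$$\nu R_0\le(a+1)\nu-H(W|M_0)-\delta_k+c\big(n-H(B_k|G_k,U)\big).\tag{8}$$

We claim that $\delta_1+\delta_k\ge\epsilon/2$ for some $k\in\{2,\dots,7\}$. This is clear if $\epsilon=\delta_k$ for such a $k$. Otherwise $\epsilon=\delta_1$. Then $H(V|U)+H(V'|U)\ge H(S,S'|U)$ gives $\delta_2+\delta_3\ge-\delta_1$, so $k=2$ or $k=3$ works.

Add (7) and (8) for this $k$ and apply Proposition 1:
$$\nu(R_0+R_1'-a-b+1)\le c\,\mathbb E\eta+c\kappa\epsilon-\epsilon/2.\tag{9}$$
In the same way, Receiver 8 gives
$$\nu(R_0-a)\le c\,\mathbb E\xi+c\kappa\epsilon.\tag{10}$$

For $0\le\mu\le\mu_0$, add $\mu$ times (10) to (9). Using (3), (6) and $cn/L=\nu$, we obtain
$$\nu\big[\mu(R_0-a)+R_0+R_1'-a-b+1\big]\le\nu h(\mu)+\big[c(1+\mu)(1+\lambda)\kappa-\tfrac12\big]\epsilon\le\nu h(\mu).$$

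Put $x=R_0-a\le1$. If $x\ge0$, concavity provides $\mu\in[0,\mu_0]$ with $h(\mu)=\mu x+f(x)$. If $x<0$, take $\mu=0$. In both cases $R_0+R_1'\le a+b-1+f(x)$. This completes the proof of Theorem 1. ∎

## VII. Conclusion

With two groupcast messages and nine receivers, every lower semicomputable concave Lipschitz curve is, after an affine normalization, the capacity boundary of a rational DM BC. Superposition coding over sufficiently long blocks achieves these regions, although some of them cannot be computed.

The number nine comes from the proof and is probably not the smallest possible. For nested messages it cannot be lowered to two, by [2]. The integers $a,b$ depend on $f$ and are very large. The channels use erasures in an essential way, so the theorem does not cover combination networks.

## Appendix A: Proof of Lemma 2

Let $\Sigma=V+V'$. The hypotheses give $H(V|U),H(V'|U)\ge N-\epsilon$, as well as $I(V;V'|U)\le3\epsilon$ and $I(V;\Sigma|U)\le3\epsilon$. By Fact 1(b), the distance $d$ between the laws of $V$ and $V'$ given $(U,\Sigma)$ is at most $13\epsilon$ on average. Choose a subspace $\Gamma_{u,z}$ by Fact 1(a) for each value $(u,z)$ of $(U,\Sigma)$.

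For any random vector $A$,
$$d[A;U_\Gamma]=H(A\bmod\Gamma)+\tfrac12(\dim\Gamma-H(A)),\qquad H(A)\le H(A\bmod\Gamma)+\dim\Gamma.$$
Thus $H(A\bmod\Gamma)$ and $\dim\Gamma-H(A)$ are both at most $2d[A;U_\Gamma]$.

Draw $\widetilde\Sigma$ from the law of $\Sigma$ given $(U,V)$, conditionally independently of $V'$. Put $J=(U,\widetilde\Sigma)$. Then
$$H(V\bmod\Gamma_J\,|J)=O(\epsilon),\qquad\mathbb E\dim\Gamma_J\le N+O(\epsilon),\qquad I(V,V';J|U)\le3\epsilon.$$
By the last bound, replacing $U$ with $J$ changes the conditional entropy of any function of $(V,V')$ by at most $3\epsilon$.

Let $\rho$ be the dimension of the projection of $\Gamma_J$ onto the first $N$ coordinates. Since $H(S|J)\le\mathbb E\rho+O(\epsilon)$, we have $\mathbb E(\dim\Gamma_J-\rho)=O(\epsilon)$. Choose $\mathbf A=\mathbf A_J$ whose graph contains a $\rho$-dimensional subspace of $\Gamma_J$.

Given $J$, the vector $F=T+\mathbf AS$ is determined by $V\bmod\Gamma_J$ and $\dim\Gamma_J-\rho$ further bits. So $H(F|J)=O(\epsilon)$.

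Put $F'=T'+\mathbf AS'$. Given $J$, the vector $\Sigma$ is equivalent to $(S+S',F+F')$, and
$$H(S+S'|F+F',J)\ge H(S|V',F,J)\ge H(V|V',J)-H(F|J)\ge N-O(\epsilon).$$
Since $H(\Sigma|J)\le N+\epsilon$, it follows that $H(F+F'|J)=O(\epsilon)$. Hence $H(F,F'|J)=O(\epsilon)$.

Now $\Lambda(V,V')$ differs from $\Lambda_{\mathbf A}(S,S')$ by a function of $(F,F',J)$. The entropy of $\Lambda_{\mathbf A}(S,S')$ given $J$ is at most $\mathbb E\operatorname{rank}\Lambda_{\mathbf A}$, and it falls short of this by at most $2N-H(S,S'|J)=O(\epsilon)$. ∎

## Appendix B: Proof of Lemma 3

Using second derivatives in the erasure probabilities to expose pairwise dependence is a known device; see [19].

Let $u_1,\dots,u_N$ be the standard basis and $v_1,\dots,v_N$ the rows of $A$. Let $I$ and $J$ contain each index independently with probabilities $q$ and $p$ respectively. Put
$$\mathcal O=\operatorname{span}\{u_j\ (j\in J),\ v_i\ (i\in I)\},\qquad F(p,q)=\mathbb E\dim\mathcal O.$$
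By submodularity, $G=F-N(p+q-pq)$ is concave in each variable. It vanishes on the boundary of the unit square, and $G(\frac12,\frac12)=\Delta:=\Delta(A)$. Hence $0\le G\le4\Delta$.

*Step 1: most vectors have a unique partner.* Differentiation gives the following expected counts, where congruence is modulo $\mathcal O$.

| Objects counted | Expected number |
|---|---|
| $i$ with $v_i\not\equiv0$ | $(1-q)F_q$ |
| $(i,j)$ with $v_i\equiv u_j\not\equiv0$ | $-(1-p)(1-q)F_{pq}$ |
| $(j,j')$ with $j\ne j'$, $u_j\equiv u_{j'}\not\equiv0$ | $-(1-p)^2F_{pp}$ |
| $(i,i')$ with $i\ne i'$, $v_i\equiv v_{i'}\not\equiv0$ | $-(1-q)^2F_{qq}$ |

If $v_i\notin\mathcal O$ and exactly one $j$ has $u_j\equiv v_i$, call $j$ the *partner* of $i$. Let $D(p,q)$ be the expected number of $i$ with $v_i\notin\mathcal O$ and no partner.

A nonzero congruence class containing $k$ of the $u_j$ and $l$ of the $v_i$ contributes
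$$l\,\mathbf 1[k\ne1]\le l-kl+k(k-1)+l(l-1).$$
The contribution of $N(p+q-pq)$ to the resulting sum cancels, so
$$D\le(1-q)G_q+(1-p)(1-q)G_{pq}-(1-p)^2G_{pp}-(1-q)^2G_{qq}.$$
Integrate against a fixed smooth nonnegative function that is compactly supported in $(0,1)^2$ and equals one on $[\frac18,\frac12]^2$. Integration by parts shows that the integral of $D$ over this smaller square is $O(\Delta)$.

Hence there are $p,q\in[\frac18,\frac14]$ with
$$D(p,q)+D(\tilde p,\tilde q)=O(\Delta),\qquad\tilde p=2p-p^2,\quad\tilde q=2q-q^2.$$
Fix them, and put $\theta=(1-p)(1-q)$.

*Step 2: the partner rarely depends on $\mathcal O$.* Take independent $\mathcal O_1,\mathcal O_2$ with parameters $(p,q)$. Their sum has parameters $(\tilde p,\tilde q)$. Concavity gives $|G_q(\tilde p,\tilde q)|=O(\Delta)$, so in expectation at least $\theta^2N-O(\Delta)$ of the $v_i$ lie outside $\mathcal O_1+\mathcal O_2$.

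All but $O(\Delta)$ of these have a partner for each of the three spaces, and the three partners must then coincide. If $t_{ij}$ is the probability that $j$ is the partner of $i$, we get
$$\sum_{i,j}t_{ij}^2\ge\theta^2N-O(\Delta).$$

Let $\pi_{ij}$ be the probability that $u_j+v_i$ lies in the span formed from $J\setminus\{j\}$ and $I\setminus\{i\}$. Let $y_i=\max_j\pi_{ij}$, attained at $j=\sigma(i)$. Then
$$t_{ij}\le\theta y_i,\qquad\sum_jt_{ij}\le\Pr(v_i\notin\mathcal O)\le(1-q)(1-py_i).$$
Therefore $\sum_iy_i(1-py_i)\ge(1-p)N-O(\Delta)$. For $p\le\frac14$ and $0\le y\le1$ we have $y(1-py)\le1-p-\frac12(1-y)$. It follows that $\sum_i(1-y_i)=O(\Delta)$.

*Step 3: the differences span a small space.* Let $\mathcal Z$ be spanned by the vectors $u_{\sigma(i)}+v_i$, and put $z=\dim\mathcal Z$. In expectation only $O(\Delta)$ of these vectors lie outside $\mathcal O$. So $\mathbb E\dim(\mathcal O\cap\mathcal Z)\ge z-O(\Delta)$.

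Choose $N-z$ of the $v_i$ that form a basis modulo $\mathcal Z$. Each belongs to $\mathcal O+\mathcal Z$ if $i\in I$ or $\sigma(i)\in J$, which has probability $1-\theta$. Hence
$$(1-\theta)N+4\Delta\ge F(p,q)\ge z-O(\Delta)+(1-\theta)(N-z),$$
and $z=O(\Delta)$.

The map $\sigma$ is injective on the chosen indices. Extend this restriction to a permutation, with matrix $\Pi$. Then $\operatorname{rank}(A+\Pi)\le2z$. ∎

## Appendix C: Local Certificates of Halting

We repeatedly use the fact that words act as permutations. The path traced by a fixed word of length $k$ therefore meets an illegal point from at most $(k+1)\beta$ starting points.

**Lemma 4.** From a Turing machine $\mathcal M$ one can construct in polynomial time a finite system $\mathcal S(\mathcal M)$ whose number of permutations, total word length, label length and rule running time are polynomial in $|\mathcal M|$. If $\mathcal M$ halts, the system has a nonempty legal structure. Otherwise every structure has $\beta\ge|\Omega|/\operatorname{poly}(|\mathcal M|)$.

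A reduction from such games to permutation tests is given in [15]. We need the polynomial bounds above, and so give a different one.

*Proof.* Write the acceptance test of Fact 2 as a circuit of polynomial size. Its inputs are the two answers, the seed and the constants; the last two count as readable. Its gates are NAND gates on readable wires, whose outputs are readable, and gates $u+zu'$ with $z$ readable. The answers are accepted when all designated output wires are zero.

Represent the bit $u$ on wire $j$ by the eigenvalue $(-1)^u$ of a matrix $U_j$. We impose the following *identities for the seed $r$*.

- The $U_j$ are commuting involutions.
- The seed, constant and output wires equal the appropriate $\pm I$.
- Each gate is computed correctly. For example, $u+zu'$ corresponds to $U\big(\frac{I+Z}2+\frac{I-Z}2U'\big)$.

Each identity has degree at most three and a bounded number of terms. In case (a) of Fact 2, the identities are satisfied by signed permutation matrices, because readable wires are diagonal and all wires commute.

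**The system.** Put $S=2^{s+1}$. A label contains an *address* $z=(z_0,r)\in\{0,1\}^{s+1}$, a *rank* $\rho\in\{0,\dots,S-1\}$, a sign for each wire, and auxiliary bits. Addresses are identified with integers below $S$. Put $q(z)=q_{z_0}(r)$. The *answer wires* of $z$ are those of player $z_0$.

The permutations are flips $\phi_0,\dots,\phi_s$, one permutation $U_j$ for each wire, and auxiliary permutations. Words $\psi,\psi_0,\dots,\psi_s$ are each a product of $2s+1$ auxiliary permutations of their own. The rule requires the following at $\omega$.

- **(R1)** $\phi_t$ flips bit $t$ of the address, and the flips are commuting involutions.
- **(R2)** $U_j$ preserves the address. Together with the signs it defines a signed permutation matrix. These matrices satisfy the identities for $r$, and commute with $\phi_0$, when applied to the basis vector of $\omega$. To check this, the label declares which words of length at most three agree at $\omega$. The rule demands those agreements and checks that the terms then cancel.
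- **(R3)** Each auxiliary permutation agrees with the identity or with a flip, as the label indicates.
- **(R4)** The address of $\psi\omega$ is $\rho(\omega)$.
- **(R5)** If $\rho(\omega)+2^t<S$, then $\psi_t\omega$ has that rank, and its question is lexicographically at least that of $\omega$. If the questions are equal, then for each $i$ the $i$th answer wires $U$ of $\omega$ and $U'$ of $\psi_t\omega$ satisfy $U'\psi_t\omega=\psi_tU\omega$ and have equal signs at these two points.

Suppose $\mathcal M$ halts, and let the perfect strategy have its basis indexed by $\Omega_0$. Take $\Omega=\Omega_0\times\{0,1\}^{s+1}$ and rank the addresses by sorting their questions. The maps $\psi,\psi_t$ act on addresses only. They can be factored as in (R3), because the Beneš network [21] realizes any permutation of $\{0,1\}^{s+1}$ with $2s+1$ layers of conditional flips. This structure is legal.

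Now let a structure have a fraction $\epsilon$ of illegal points. Call a quantity *small* if it is at most $C|\mathcal M|^C\epsilon^{1/C}$ for an absolute constant $C$. "Almost all" means all but a small fraction. We construct a strategy whose losing probability is small. By Fact 2(b), this proves the lemma.

**Step 1: coordinates.** For a vector $v$ let $\phi^v$ be the corresponding ordered product of flips. Choose a uniform address $z^*$, let $\Omega_0$ be the set of points with that address, and put $\pi(\omega)=\phi^{z(\omega)+z^*}\omega$.

For uniform $\omega$, the exponent is uniform and independent of $\omega$. So (R1) implies, except with small probability, that $\pi(\omega)\in\Omega_0$ and $\pi(\phi_t\omega)=\pi(\omega)$ for all $t$.

The map $(\pi,z)$ is injective, and $\mathbb E|\Omega_0|S=|\Omega|$. We can thus fix $z^*$ so that these properties hold at almost all points and $(\pi,z)$ covers almost all of $\Omega_0\times\{0,1\}^{s+1}$. By (R3), $\psi$ and the $\psi_t$ preserve $\pi$ at almost all points.

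Transport the wires to these coordinates and extend the resulting partial injections. This gives signed permutation matrices $U_j(z)$ on $\mathbb C^{\Omega_0}$. By (R2), for almost all $z$ they satisfy the identities with small error in $\|\cdot\|_2$, and they change by a small amount when $z_0$ is flipped.

**Step 2: answers depend only on questions.** We adapt the sortedness test of [20]. By (R4), $(\pi,\rho)$ is also a bijection up to small fractions.

At position $(\pi(\omega),\rho(\omega))$ of a table, record the question of $\omega$ and, for each answer wire $U$, the point $\pi(U\omega)$ and the sign. Write $\vartheta\preceq\vartheta'$ if two entries are identical or the first has a strictly smaller question. This relation is transitive. Missing entries are incomparable with all others.

By (R5), only a small fraction of positions violate $\preceq$ with the entry $2^t$ places to their right. By transitivity and binary expansion, the same holds for every fixed distance, with a uniform bound.

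Call an entry *good* if it is present and, for every $t\le s+1$, it violates the order with fewer than $2^t/4$ of the entries within distance $2^t$ on each side. By Markov's inequality almost all entries are good.

Take two good entries in one row, at distance $k$, and choose $t$ with $k\le2^t<2k$. Fewer than $k$ entries of the interval joining them violate the order with either one. So some entry of the interval lies between them in the order $\preceq$. In particular, good entries in one row with the same question are identical.

Hence, if $z$ is uniform and $z'$ is uniform subject to $q(z')=q(z)$, the answer matrices of $z$ and $z'$ have small expected distance.

**Step 3: rounding.** For almost all $z$, the map $c\mapsto\prod_jU_j(z)^{c_j}$ on binary vectors satisfies Fact 3 with a small parameter. We obtain commuting Hermitian involutions $V_j(z)$ at small distance from $U_j(z)\oplus I$. Pad them with identity blocks of small relative size so that all have the same dimension. Set $V_j(z)=I$ for the remaining addresses.

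For each question $q$, choose the address with that question whose answer matrices $V_j$ have the least average distance to those of the other such addresses. Use these matrices as the strategy for $q$.

Let $z=(0,r)$ with $r$ uniform; the following statements hold on average over $r$. The joint spectral measure of the $V_j(z)$ under $\tau$ is a random assignment to the wires. The polynomial of a violated identity has absolute value bounded below by a constant, so the assignment violates some identity with only small probability. If $Q_u,Q'_v$ are the spectral projections of the two answers, the sum of $\|Q_uQ'_v\|_2^2$ over rejected pairs is therefore small.

Let $P_u,P'_v$ be the projections of our strategy for $q_0(r),q_1(r)$. By Steps 1 and 2, its matrices are at small distance from the corresponding $V_j(z)$, and so are all their ordered products. Parseval's identity then shows that $\sum_u\|P_u-Q_u\|_2^2$ and $\sum_v\|P'_v-Q'_v\|_2^2$ are small. Finally,
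$$\sum_{u,v}\|P_uP'_v-Q_uQ'_v\|_2^2\le2\sum_u\|P_u-Q_u\|_2^2+2\sum_v\|P'_v-Q'_v\|_2^2.$$
Since $\tau(P_uP'_v)=\|P_uP'_v\|_2^2$, the losing probability is small. ∎

## Appendix D: Proof of Theorem 2

We first build a system with a fixed number of permutations, labels of arbitrary length, and a rule that runs in polynomial time. We then make it finite.

### A. Trees of Claims

A *claim* is a pair $(N,k)$, where $k=(k_1,k_2)$ consists of two integers written with exactly $N$ bits. It is *true* if $k_2=0$ or $k_2/2^N<f(k_1/2^N)$. If $(N,k)$ is true, so is $(N-1,\lfloor k/2\rfloor)$. In time polynomial in $N$ one can write down a machine that halts exactly when the claim is true. Let $\mathcal S_{N,k}$ be its system from Lemma 4.

A *tree point* is labelled by a claim and a side bit. If $N=0$, it is flagged as a *leaf*. If $N\ge1$, it carries the two marks $k_1\bmod2$ and $k_2\bmod2$. In that case two permutations must lead to its *children*, which are tree points with claim $(N-1,\lfloor k/2\rfloor)$ and side bits 0 and 1 respectively. Each point is a child of at most one legal point.

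A *certificate point* has no flags or marks. Let $\mathcal I$ be the set of all suffixes of the reduced words of $\mathcal S_{N,k}$, together with the letters and their inverses. Number its elements from zero. The label consists of:

- a *tag* $(N,k,j)$ with $1\le j\le p(N)$, where the polynomial $p$ is fixed below;
- a triple $i\in\mathcal I^3$;
- a view for $\mathcal S_{N,k}$.

Certificate points with $i=(0,0,0)$ are *origins*. There are permutations $t_r,\alpha_r$ for $r=1,2,3$, and $\gamma$. The rule requires the following.

1. $t_r^{\pm1}$ changes $i_r$ by $\pm1$ modulo $|\mathcal I|$ and preserves the rest of the label. The $t_r$ commute.
2. $\alpha_r$ preserves the tag and the triple, and commutes with $t_{r'}$ for $r'\ne r$. If $i_1=i_2=i_3$, then $\alpha_1=\alpha_2=\alpha_3$.
3. If $i_1i_2=i_3$ in the free group, then $\alpha_1\alpha_2=\alpha_3$.
4. If the view has an entry for $i_1$, it equals the empty-word entry of the view at the image under $\alpha_1$. The rule of $\mathcal S_{N,k}$ does not reject the view, and $\alpha_1=\alpha_2$ if it lists the pair $(i_1,i_2)$.
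5. $\gamma$ takes a tree point with $N\ge1$ to an origin with tag $(N,k,1)$. It takes an origin with tag $(N,k,j)$, $j<p(N)$, to one with tag $(N,k,j+1)$.

A legal structure $\Omega'$ for $\mathcal S_{N,k}$ satisfies requirements 1–4 on $\Omega'\times\mathcal I^3$, with $\alpha_r(\omega,i)=(i_r\omega,i)$.

Conversely, fix a tag, and suppose $\beta'$ points with this tag are illegal. Put $t^i=t_1^{i_1}t_2^{i_2}t_3^{i_3}$ and $\sigma_w=t_1^{-w}\alpha_1t_1^w$, identifying $w$ with its number. A path of $t_r^{\pm1}$ and $\alpha_r$ steps keeps its tag up to its first illegal point.

So, for all but $\operatorname{poly}(N)\beta'$ origins $\omega$ with this tag, requirements 1 and 2 show that $\sigma_w\omega$ is an origin with the same tag and that
$$\alpha_rt^i\omega=t^i\sigma_{i_r}\omega\quad\text{for all }r,i.$$
Requirement 3 then gives $\sigma_u\sigma_v\omega=\sigma_{uv}\omega$ whenever $u,v,uv\in\mathcal I$.

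Repair the maps $\sigma_w$ for letters $w$ to permutations of these origins, and label each origin by its empty-word entry. By requirement 4 we obtain a structure for $\mathcal S_{N,k}$ with at most $\operatorname{poly}(N)\beta'$ illegal points. By Lemma 4 we can choose $p$ so that, for a false claim, $\beta'$ is at least $1/p(N)$ times the number of origins with this tag.

Suppose a false claim labels $n'$ legal tree points and $\beta''$ illegal certificate points. By requirement 5, each of its $p(N)$ tags has at least $n'-\beta''$ origins. Hence $\beta''\ge n'-\beta''$. Summing over false claims, at most $2\beta$ legal tree points have a false claim.

Fix $\mu\ge0$. For a tree point $v$ with a true claim, put
$$\Phi(v)=\min\{2^Nh(\mu)-\mu k_1-k_2,\ 1+\mu\}\ge0.$$
A leaf has $\Phi=h(\mu)$. If $v$ is legal and has children $v_0,v_1$, then
$$\mu(k_1\bmod2)+(k_2\bmod2)\le\Phi(v_0)+\Phi(v_1)-\Phi(v).$$
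Indeed, equality holds before the truncation at $1+\mu$. If the children's values are truncated, the right-hand side is at least $1+\mu$. If only $\Phi(v)$ is truncated, the right-hand side increases.

Sum this inequality over the legal non-leaf tree points with true claims. Each of their children is another such point, a leaf, or illegal, so the sum telescopes. At most $3\beta$ other points carry marks. We obtain
$$\mu\xi+\eta\le h(\mu)\cdot\#\text{leaves}+4(1+\mu)\beta.\tag{11}$$

Now let $(x,y)=k/2^N$ be as in Theorem 2(a). Take many full binary trees with root claim $(N,k)$. Each has $2^N$ leaves and carries $k_1$ and $k_2$ marks of the two kinds. Choose the number of trees divisible by the sizes of legal structures for the $N$ claims that need certificates, and attach those certificates. This gives a legal structure with $(\xi,\eta)=(x,y)\cdot\#\text{leaves}$.

For every fixed $C$, this structure satisfies
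$$\sum_\omega(1+|\ell(\omega)|)^C\le\#\text{leaves}\cdot\sum_{j\ge0}2^{-j}\operatorname{poly}(j)=O(\#\text{leaves}),\tag{12}$$
with a constant independent of $N$ and $k$.

### B. Passing to a Finite System

We encode computations on grids, as in [22]. Fix a one-tape machine that receives a view on parallel tracks, one for each $w\in\mathcal W$. Each track holds a string, an end marker and then blanks. In polynomial time the machine computes the output of the rule, the leaf flag and the marks, and then keeps displaying them in its state.

Replace each point by the rectangular space-time diagram of this computation, and identify the point with the lower left *corner*. The finite system has the old permutations, permutations $e$ (east) and $u$ (up), and a permutation $\rho_w$ for each $w\in\mathcal W$. A label holds a cell of the diagram, four bits indicating the sides on which the cell lies, and the claimed result. The rule requires the following.

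1. Off the east side, $e$ leads to a cell off the west side with the same top and bottom bits. Off the top side, $u$ leads to a cell off the bottom side with the same east and west bits. These steps preserve the claimed result, and $eu=ue$ off the top and east sides.
2. The bottom row is a well-formed initial configuration, consecutive rows obey the transition function, and the head stays inside. The top row displays the claimed result, which is not a rejection.
3. The old permutations and their inverses take corners to corners. At a corner, the flag and marks are the claimed ones, the claimed pairs of words agree, and $\rho_w=w$. Other cells have no flags or marks.
4. At a bottom cell where track $w$ is not blank, its symbol equals the symbol on the empty-word track at the image under $\rho_w$. Unless this symbol is the end marker, $\rho_we=e\rho_w$.

A legal structure of the old system gives a legal structure of the new one, after the partial injections are extended to permutations. Since each $w$ is a permutation, (12) shows that the structures built above have at most $L\cdot\#\text{leaves}$ cells, for a fixed integer $L$.

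Conversely, take any structure of the finite system. Label each corner by the string read eastward on its empty-word track up to the first end marker, or by the empty string if there is none. Repair the old permutations on the set of corners, which changes $O(\beta)$ values.

From a corner, walk east to the east side, and from each cell of this walk go up to the top. Each walk ends or meets an illegal point, since otherwise it would return to its start, contrary to requirement 1.

If no illegal point is met, requirements 1, 2 and 4 show that these cells form the computation on the true view of the corner. By requirement 3 the corner is then legal in the old system and has the correct flag and marks, apart from $O(\beta)$ corners affected by the repair.

If a walk meets an illegal point, the first such point determines the corner: go down to the first bottom cell, then west to the first corner. So this happens for at most $\beta$ corners. Thus (11) holds for the finite system, with a larger constant in place of 4.

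Finally, allow blank labels, on which requirements 1–4 impose nothing. Give every label a counter modulo $L$, and add a permutation that must increase the counter by one. Require every leaf to have counter zero.

In any structure, each counter value then occurs at least $\#\text{leaves}-\beta$ times. So $\#\text{leaves}\le|\Omega|/L+\beta$. Together with (11) and $h(\mu)\le1+\mu$, this proves (3).

Pad the legal structures above with blank points until $|\Omega|=L\cdot\#\text{leaves}$, and assign the counters so that the leaves are the points with counter zero. This proves part (a). ∎
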